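\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand\QQ{\mathbb{Q}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\PP{\mathbb{P}}
\newcommand\A{\mathbb{A}}
\newcommand\fo{\mathfrak{o}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\fe{\mathfrak{e}}
\newcommand\fD{\mathfrak{D}}
\newcommand\fM{\mathfrak{M}}
\newcommand\cX{\mathcal{X}}
\newcommand\cV{\mathcal{V}}
\newcommand\cU{\mathcal{U}}
\newcommand\cG{\mathcal{G}}
\newcommand\cP{\mathcal{P}}
\newcommand\cF{\mathcal{F}}
\newcommand\cO{\mathcal{O}}
\newcommand\cL{\mathcal{L}}
\newcommand\bN{\mathbf{N}}
\newcommand\x{\mathbf{x}}
\newcommand\ve{\varepsilon}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\lap{\lessapprox}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
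\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Pairs of quadratic polynomials and norm forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a number field $k$, let $P_1(t)$ be an irreducible quadratic polynomial and let $P_2(t)\neq0$ have degree at most two. We prove that the Brauer--Manin obstruction controls the Hasse principle and weak approximation for
\[P_1(t)P_2(t)=\bN_{K/k}(\x)\neq0\]
when $K/k$ is any quartic extension, and for $P_1(t)=P_2(t)\bN_{K/k}(\x)\neq0$ when $K/k$ is arbitrary. Both results come from a fibration theorem which allows non-split fibres over two quadratic points, with no restriction on their splitting fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

For a smooth, proper, geometrically integral variety $\cX$ over a number field $k$, class field theory gives the inclusions
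\[
\cX(k)\subseteq\cX(\A_k)^{\Br}\subseteq\cX(\A_k).
\]
The Hasse principle asks that the first set be non-empty whenever the last one is, and weak approximation asks that it be dense there. We say that $\cX$ has property (BM) if $\cX(k)$ is dense in the Brauer--Manin set $\cX(\A_k)^{\Br}$. Colliot-Th\'el\`ene \cite{CT} has conjectured that every rationally connected variety has this property. For such varieties it is a birational invariant, and we attribute it to an open variety when it holds for the smooth proper models.

A basic test for the conjecture is the equation
\begin{equation}\label{eq:norm}
P(t)=\bN_{K/k}(x_1,\dots,x_n)\neq0,
\end{equation}
in which $P\in k[t]$ and $\bN_{K/k}$ is the norm form of an extension of degree $n$. If $P$ has at most one root then \eqref{eq:norm} is a torsor under a torus, and (BM) is due to Sansuc \cite{San} and Voskresenski\u{\i}. Geometric arguments give (BM) when $n=2$ and $\deg P\le4$ (Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer \cite{CSS}), and when $n=3$ and $\deg P\le3$ (Colliot-Th\'el\`ene and Salberger \cite{CS}). Over $\QQ$, Heath-Brown and Skorobogatov \cite{HBS} treated polynomials with two rational roots, and Browning and Matthiesen \cite{BM} treated all polynomials that split into linear factors.

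Irreducible quadratics were taken up by Browning and Heath-Brown \cite{BHB}. They proved the Hasse principle and weak approximation when $k=\QQ$ and $K$ is a quartic field containing a root of $P$. Derenthal, Smeets and Wei \cite{DSW} extended this to any $k$, and obtained (BM) for arbitrary $K$ when $k=\QQ$. Sieve methods reach some polynomials with cubic factors, or with several quadratic factors, as shown by Irving \cite{Irv} and Shute \cite{Shu}. They require that only a small proportion of primes fail to be local norms from $K$. For a product of two quadratics and a field with Galois group $S_n$, for instance, \cite[Corollary~1.2]{Shu} has to exclude a list of degrees which contains $n=4$.

Our main result admits a second quadratic polynomial, with no condition on the Galois group of $K$ or on the ground field.

\begin{theorem}\label{t:norm}
Let $K/k$ be an extension of number fields of degree $n$. Let $P_1\in k[t]$ be an irreducible quadratic polynomial, let $P_2\in k[t]$ be non-zero of degree at most $2$, and let $e_1,e_2$ be integers with $n\mid2(e_1+e_2)$. Then the variety
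\[
P_1(t)^{e_1}P_2(t)^{e_2}=\bN_{K/k}(\x),\qquad P_1(t)P_2(t)\neq0,
\]
has property \textup{(BM)}. If $n\ge4$ and the normal closure of $K/k$ has Galois group $S_n$, then it satisfies the Hasse principle and weak approximation.
\end{theorem}

The choice $e_1=e_2=1$ gives $P_1P_2=\bN_{K/k}(\x)$ for every quartic extension. The choice $e_1=1$, $e_2=-1$ gives $P_1=P_2\bN_{K/k}(\x)$ for every extension. In either case $P_2=1$ returns the equation of \cite{BHB}.

The theorem is a case of a statement about fibrations $\cX\to\PP^1_k$. A fibre is \emph{split} if it has a geometrically integral open subset, and the \emph{rank} is the total degree of the closed points with non-split fibre. One asks whether (BM) passes from the fibres to $\cX$. Over $\QQ$ this is known if all the non-split fibres lie over rational points (Harpaz and Wittenberg \cite{HW}, using work of Matthiesen \cite{Mat}), and in rank $3$ if one of them does (Browning and Schindler \cite{BS}). Over any $k$, Harpaz, Wei and Wittenberg \cite{HWW} settle rank $2$, and rank $3$ under conditions on the splitting fields. We also mention the recent work of Achenjang and Woo \cite{AW}, which applies prime values of linear forms and a single quadratic form to the Brauer--Manin obstruction. We shall prove the following result in rank $4$. Its essential case is that of two quadratic points.

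\begin{theorem}\label{t:fib}
Let $\cX$ be a smooth, proper, irreducible variety over a number field $k$, and let $\cX\to\PP^1_k$ be a dominant morphism with rationally connected geometric generic fibre. Suppose that the non-split fibres lie over a reduced divisor of degree $4$ which contains a closed point of degree $2$. If all but finitely many fibres over $\PP^1(k)$ have property \textup{(BM)}, then so does $\cX$.
\end{theorem}

We have not been able to allow a further non-split fibre. Thus the equation $P_1P_2=\bN_{K/k}(\x)$ for general $n$ is not covered, and neither are irreducible cubic or quartic polynomials.

Behind Theorem \ref{t:fib} are the auxiliary varieties of \cite{HW}. Let $\fD$ be a reduced divisor on $\A^1_k$. For each closed point $m\in\fD$, write $t_m$ for the image of $t$ in $k(m)$, and choose $b_m\in k(m)^\times$ and a finite extension $L_m/k(m)$. Let $W$ be the $k$-variety given by
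\begin{equation}\label{eq:W}
z_1-t_mz_2=b_mN_{L_m/k(m)}(x_m)\qquad(m\in\fD),
\end{equation}
where $(z_1,z_2)\neq(0,0)$ and, for each $m$, at most one of the linear factors of $N_{L_m/k}$ over $\bar k$ vanishes at $x_m$.

\begin{theorem}\label{t:SA}
Suppose that $\fD$ has degree $4$ and contains a closed point of degree $2$. Then $W$ satisfies strong approximation off any finite place $v_0$. That is, every point of $W(\A_k)$ can be approximated by points of $W(k)$ in the ad\`elic topology away from $v_0$.
\end{theorem}

We outline the proof. Grouping the equations \eqref{eq:W} into two blocks of degree $2$, we obtain two quadratic subalgebras $k_1,k_2$ of $M_2(k)$, and we need a vector $z\in k^2$ which is a norm for both. Following \cite{BHB}, we use the multiplicativity of norms to introduce extra variables, and count solutions of
\[
\alpha\varpi w=\beta y\qquad(\alpha,\varpi\in k_1,\ \beta\in k_2).
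\]
Here $\varpi w$ and $y$ have size $X$, the matrix $\varpi$ is a small power of $X$ in size, and $\alpha,\beta$ are products of boundedly many primes slightly larger than $\log X$. As in \cite{BHB}, the weight attached to $w$ is split into an explicit approximation and a remainder. The resulting main term is estimated in \S~\ref{s:main}.

For the remainder we cannot use the bilinear estimate of \cite{BHB}, which needs one weight to depend on a linear form in $z$. Instead we take a high power of the operator defined by the matrices $\beta^{-1}\alpha$. We show in \S~\ref{s:bil} that a typical long word in these matrices can almost be recovered from its product. Since few primes are available, the products have few determinants, and so they nearly fill the set of all matrices with those determinants. We may then average over this larger set. That average is estimated in \S~\ref{s:cor}, with the help of $\varpi$. High powers of an operator defined by small prime divisors appear in the work of Helfgott and Radziwi\l\l\ \cite{HR}. The plan of first showing that a walk spreads out, and then applying a mixing estimate, is familiar from Bourgain and Gamburd \cite{BG}. Our use of $\varpi$ is in the spirit of K\'atai \cite{Kat}.

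\section{Deduction of Theorems \ref{t:norm} and \ref{t:fib}}

We use the fibration theorem of \cite[\S~4]{HWW}, in which the hypothesis called Conjecture $\mathrm{F}_+$ is supplied by \cite[Proposition~6.1]{HWW}. Together these give the following statement.

\begin{lemma}[Harpaz, Wei and Wittenberg]\label{l:HWW}
Let $\cX$ be smooth, proper and irreducible, and let $\cX\to\PP^1_k$ be dominant with rationally connected geometric generic fibre. Suppose that the fibres outside $\fD$ are split, and that the fibre over $m\in\fD$ becomes split over $L_m$. Assume that, for every choice of the $b_m$, the variety $W$ satisfies strong approximation off every finite place. If all but finitely many fibres over $\PP^1(k)$ have property \textup{(BM)}, then so does $\cX$.
\end{lemma}

Suitable fields $L_m$ exist, since every fibre has a component of multiplicity one by Graber, Harris and Starr \cite{GHS}. After a change of coordinate on $\PP^1_k$, Theorem \ref{t:fib} is therefore a consequence of Theorem \ref{t:SA}.

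For Theorem \ref{t:norm}, write $P_i(t)=F_i(t,1)$ with binary quadratic forms $F_i$. The substitution $t'=1/t$, $\x'=t'^{\,2(e_1+e_2)/n}\x$ turns the equation into
\[F_1(1,t')^{e_1}F_2(1,t')^{e_2}=\bN_{K/k}(\x').\]
So our variety is open in a torsor, under the norm one torus of $K/k$, over the complement of $F_1F_2=0$ in $\PP^1_k$. Let $\cX\to\PP^1_k$ be a smooth compactification of this torsor. Its non-split fibres lie over zeros of $F_1F_2$, and these are contained in a divisor of the kind allowed in Theorem \ref{t:fib}. Almost all rational fibres are smooth compactifications of torsors under a torus, and have (BM) by \cite{San}. Hence $\cX$ has (BM).

Suppose now that the Galois group is $S_n$, with $n\ge4$. We show that $\Br\cX$ consists of constant classes. By a theorem of Voskresenski\u{\i} and Kunyavski\u{\i} (see \cite{Vos}), the group $H^1(S_n,\operatorname{Pic})$ of a smooth compactification of the norm one torus vanishes. Hence every class in $\Br\cX$ comes from some $\mathcal B\in\Br k(t)$ (see \cite[\S~2.1]{HWW}). The residue of $\mathcal B$ is zero at each point with split fibre. At any other point $m$ it is killed by $K\otimes_kk(m)$, because the fibration has a section over $K$. But $[k(m):k]\le2$, so that the Galois group over $k(m)$ contains $A_n$. Thus $K\otimes_kk(m)$ is a field containing no non-trivial abelian extension of $k(m)$. All residues of $\mathcal B$ therefore vanish, and $\mathcal B\in\Br k$.

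\section{Preliminaries for Theorem \ref{t:SA}}\label{s:prelim}

Let $\fo$ be the ring of integers of $k$, let $k_\infty=k\otimes\RR$ and put $\kappa=[k:\QQ]$. Write $\fD=\fD_1+\fD_2$, where $\fD_1$ is a closed point of degree $2$, and set
\[
k_i=\prod_{m\in\fD_i}k(m),\qquad L_i=\prod_{m\in\fD_i}L_m.
\]
We embed all the $L_m$ in a finite Galois extension $E/k$. The map $\psi_i(z)=(b_m^{-1}(z_1-t_mz_2))_{m\in\fD_i}$ is a linear isomorphism $k^2\to k_i$, through which we regard $k_i$ as a subalgebra of $M_2(k)$. After rescaling $z$ we have $\psi_i^{-1}(\fo_{k_i})\subseteq\fo^2$. Put $\Phi_i=\psi_i^{-1}\circ N_{L_i/k_i}$, so that
\[\Phi_i(x'x)=N_{L_i/k_i}(x')\Phi_i(x).\]
Let $\cU_i$ be the set of $x$ at which at most one linear factor of $N_{L_i/k}$ vanishes. In suitable coordinates over $\bar k$, the map $\Phi_i$ is a pair of products of disjoint sets of variables. Hence it is smooth and nowhere zero on $\cU_i$, and
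\[
W=\{(x_1,x_2)\in\cU_1\times\cU_2:\Phi_1(x_1)=\Phi_2(x_2)\}.
\]

Choose $J_i\in M_2(\fo)$ of trace zero with $k_i=k[J_i]$. Put $\cO_i=\fo[J_i]$ and $Q_i(z)=\det(z,J_iz)$. Then $Q_i$ is a multiple of $N_{k_i/k}\circ\psi_i$, and $Q_i(\alpha z)=\det(\alpha)Q_i(z)$ for $\alpha\in k_i$. The form $Q_i$ defines $\fD_i$, so that $J_2\notin k_1$. For $B\in M_2(k)$ the matrix $[B,J_1]=BJ_1-J_1B$ anticommutes with $J_1$, and so its kernel is a vector space over the field $k_1$. Consequently
\begin{equation}\label{eq:comm}
\det[B,J_1]\neq0\quad\text{for all }B\in M_2(k)\setminus k_1.
\end{equation}
Modulo a prime not dividing $\det[J_2,J_1]$, the matrices $J_1,J_2$ have no common eigenvector. Equivalently, $Q_1$ and $Q_2$ have no common non-trivial zero there. We write $\bar B$ for the adjugate of $B$.

We now turn Theorem \ref{t:SA} into a counting problem, much as in \cite[\S~3]{BS}. Take a point $(x_{1,v},x_{2,v})_v$ of $W(\A_k)$. Let $S$ consist of the archimedean places and all places above the rational primes up to some large bound. In particular $v_0\in S$, and outside $S$ the extension $E/k$ is unramified, the $\psi_i$ identify the integral structures, and $2\det(J_1J_2[J_2,J_1])$ is a unit. We need a point of $W(k)$, integral outside $S$, which is close to the given point at each place of $S\setminus\{v_0\}$.

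After a small perturbation the $x_{i,v}$ are invertible for $v\in S$. An element $u\in k^\times$ acts on $W$, multiplying $z$ by $u^{[E:k]}$ and $x_m$ by $u^{[E:k]/[L_m:k(m)]}$. Using an $S$-unit we may suppose that the $x_{i,v}$ are integral at the finite places of $S$. Let $M$ be a sufficiently divisible positive integer, divisible by exactly these places. Define $\cG_i$ to be the set of $x\in\fo_{L_i}$ such that
\[
x\equiv x_{i,v}\ (\mathrm{mod}\ M)\quad\text{for }v\mid M,\qquad
x\bmod\fp\in\cU_i\quad\text{for }\fp\nmid M.
\]
The second condition says that at most one prime of $L_i$ above $\fp$ divides $x$, and that such a prime has degree one over $\fp$. For real $\la>0$, let $[\la]\in L_i\otimes\RR$ have the real number $\la^{1/[L_m:k(m)]}$ as its component at $m$. Then $\Phi_i([\la]x)=\la\Phi_i(x)$.

It suffices to find, for every large $\la$, a solution of
\begin{equation}\label{eq:goal}
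\Phi_1(y_1)=\Phi_2(y_2),\qquad y_i\in\cG_i,\qquad[\la]^{-1}y_i\text{ in a given neighbourhood of }x_{i,\infty}.
\end{equation}
Indeed, by the unit theorem the quotient of $(k_\infty^\times/\RR_{>0})\times\prod_{v\mid M,\,v\neq v_0}\fo_v^\times$ by $\fo^\times$ is compact. Hence there are elements $u\in\fo$ of arbitrarily large norm, which are units away from $v_0$ and whose images in this product tend to $1$. We take $\la=|N_{k/\QQ}(u)|^{[E:k]/\kappa}$ and apply $u^{-1}$ to $(y_1,y_2)$.

Choose smooth functions $\omega_i\ge0$ on $L_i\otimes\RR$, positive at $x_{i,\infty}$ and supported near it. Since $\Phi_i$ is a submersion there, the push-forward of $\omega_i(x)\,dx$ is $\Omega_i(z)\,dz$, with $\Omega_i$ smooth and compactly supported. Here the integer lattices are given covolume $1$. In the same way, Haar measure on the prescribed class modulo $M$ pushes forward to a locally constant density $\nu_i$ on $\prod_{v\mid M}\fo_v^2$. The existence of the local points gives
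\begin{equation}\label{eq:pos}
\int\Omega_1\Omega_2>0,\qquad\int\nu_1\nu_2>0.
\end{equation}

For a vector or matrix over $k_\infty$, let $|\cdot|$ be the $\kappa$-th power of its largest Euclidean or operator norm at an archimedean place. With this normalisation $\fo^r$ has $O(Z^r)$ points with $|z|\le Z$, for $Z\ge1$. Put $\delta(A)=|N_{k/\QQ}(\det A)|$. This is the product of the $2\kappa$ singular values of $A$, whence
\begin{equation}\label{eq:inv}
|A|\le R\,\delta(A)^{1/2}\quad\Longrightarrow\quad|A^{-1}|\le R^{2\kappa-1}\delta(A)^{-1/2}.
\end{equation}

We shall use small constants $\sigma,\zeta,\ve>0$ and a large even integer $j$, chosen in this order, with $\zeta$ a power of $\frac12$. For $X\to\infty$ we put
\[
\cL=\log X,\qquad U=\cL^{1/(1-\ve)},\qquad Y=\tfrac12X^{\zeta(1-\zeta)/8}.
\]
Implied constants may depend on all the fixed data, and $A\lap B$ means $|A|\le X^{o(1)}B$. We are stricter about exponents. The constants in exponents $O(\sigma)$, $O(\zeta)$, $O(\ve)$ depend only on $[E:\QQ]$. Exponents $O(1)$, and positive exponents $\eta$, may also depend on $\sigma$ and $\zeta$, but never on $\ve$ or $j$. The value of $\eta$ may change from line to line. Functions on $\fo^2$ are extended by zero to $k^2$, and $\|\cdot\|_2$ is the norm on $\ell^2(\fo^2)$.

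The extra variables come from Hecke's prime number theorem (see Mitsui \cite{Mit}). For a fixed modulus $M_1$ and a fixed neighbourhood of $1$ in $E\otimes\RR$, it provides $\gg Z/\log Z$ elements $\xi\in\fo_E$ of prime norm, with $\xi\equiv1$ (mod $M_1$) and with $Z^{-1/[E:\QQ]}\xi$ in the neighbourhood. We let the neighbourhood shrink slowly as $Z$ grows. Given $\xi$ and $m\in\fD_i$, let $\tilde\pi\in L_i$ have component $N_{E/L_m}(\xi)$ at $m$, and component $1$ at the other point of $\fD_i$ if there is one. Put
\[\pi=N_{L_i/k_i}(\tilde\pi),\qquad\fp_\pi=(\det\pi).\]
Then $\fp_\pi$ is a principal prime ideal, whose norm is the prime number $\delta(\pi)$. We take for $M_1$ a power of $M$ so large that $\pi$ lies in $\cO_i$ and leaves $\nu_1$ and $\nu_2$ invariant.

Taking $Z=3U/2$, we obtain disjoint sets $S_{i,1},\dots,S_{i,j}\subset\cO_i$ for $i=1,2$, each with at least $U/(\log U)^2$ elements. We call these elements \emph{letters}, and arrange that they have pairwise distinct norms $\delta(\pi)\in[U,2U]$. Each set uses a single point $m$, and if $\fD_2$ has two points then each is used for $j/2$ sets. Put $\Pi_i=S_{i,1}\cdots S_{i,j}$. Then
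\begin{equation}\label{eq:close}
\pi^{-1}\pi'=1+o(1)\quad(\pi,\pi'\in S_{i,l}),\qquad
\alpha=(3U/2)^{j/2\kappa}(1+o(1))\quad(\alpha\in\Pi_i).
\end{equation}
Taking $Z=3Y/2$, we obtain a set $\cP\subset\cO_1$ of at least $Y/\cL^2$ elements $\varpi=(3Y/2)^{1/2\kappa}(1+o(1))$, with distinct prime norms in $[Y,2Y]$.

Let $\cV$ be the set of $z\in\fo^2$ which are non-zero modulo $\fp_\pi$ for every letter $\pi$. With $\la_2=X^{1/\kappa}$ and $\la_1=(3Y/2)^{-1/2\kappa}\la_2$, we define
\[
a_i(z)=\sum_{\substack{x\in\cG_i\\ \Phi_i(x)=z}}\omega_i([\la_i]^{-1}x),
\qquad
\mathcal N=\sum_{\alpha\in\Pi_1}\sum_{\varpi\in\cP}\sum_{\beta\in\Pi_2}\
\sum_{\substack{w,y\in\fo^2\\ \alpha\varpi w=\beta y\in\cV}}a_1(w)a_2(y).
\]

\begin{lemma}\label{l:suffice}
Theorem \ref{t:SA} follows if $\mathcal N>0$ for all large $X$.
\end{lemma}

\begin{proof}
Given $\la$, define $X$ by $\la=(3U/2)^{j/2\kappa}\la_2$. We have a solution of $z=\alpha\varpi\Phi_1(x_1)=\beta\Phi_2(x_2)$. Let $y_1$ be the product of $x_1$ with the lifts $\tilde\pi$ of the prime factors $\pi$ of $\alpha\varpi$, and define $y_2$ likewise from $x_2$ and $\beta$. All conditions in \eqref{eq:goal} hold, except perhaps for $y_i\bmod\fp_\pi\in\cU_i$, where $\pi\in\cO_i$ is one of these factors.

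This can fail only if some prime $\mathfrak P$ of $L_i$ above $\fp_\pi$ divides $x_i$. The other side of the equation shows that $z\not\equiv0$ (mod $\fp_\pi$). So $\mathfrak P$ lies above the prime $(\pi)$ of $k_i$, rather than above $(\bar\pi)$. On replacing $\xi$ by a suitable conjugate over $k(m)$, we may therefore suppose that $\tilde\pi$ generates $\mathfrak P$. This changes neither $\pi$ nor the congruence and size conditions, and it puts $y_i\bmod\fp_\pi$ in $\cU_i$.
\end{proof}

\section{The functions $a^\sharp$ and $a_0$}\label{s:approx}

Let $\fp\nmid M$. Since $\Phi_i$ is smooth on $\cU_i$, the push-forward of the uniform probability measure on $\cU_i(\fo_\fp)$ has a density $1+\Delta_{i,\fp}(z)$ depending only on $z\bmod\fp$. The function $\Delta_{i,\fp}$ has mean zero. Modulo $\fp$ all the fibres have codimension $2$ and bounded degree, and those with $Q_i(z)\neq0$ are torsors under a torus. Hence
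\begin{equation}\label{eq:Delta}
\Delta_{i,\fp}(z)\ll (N\fp)^{-1}+1_{\fp\mid Q_i(z)},
\end{equation}
with a constant depending only on $[E:\QQ]$. The measure of $\cU_i(\fo_\fp)$ is $1+O((N\fp)^{-2})$. We absorb the product of these measures, which is positive, into $\nu_i$.

\begin{lemma}\label{l:equi}
There is a constant $c>0$, depending only on $[E:\QQ]$, with the following property. If $F$ is a function on $\fo^2/q\fo^2$ bounded by $1$, where $q$ is a positive integer, and $G$ is smooth on $k_\infty^2$, then
\[
\la_i^{-2\kappa}\sum_za_i(z)F(z)G(z/\la_i)
=\int G\,\Omega_i\int_{\widehat\fo^2}F\nu_i\prod_{\fp\mid q,\ \fp\nmid M}(1+\Delta_{i,\fp})
+O(q\|G\|_{C^1}X^{-c}).
\]
\end{lemma}

\begin{proof}
The variable $x$ runs over a box of volume $\asymp\la_i^{2\kappa}$, whose sides exceed $X^{c_0}$ for some $c_0>0$. We use inclusion and exclusion over the square-free ideals $\fe$, coprime to $M$, such that $x\bmod\fp\notin\cU_i$ for all $\fp\mid\fe$. When $N\fe\le Z$ we split into classes modulo $qMN\fe$ and replace sums by integrals. The total relative error is $O(qZ^2\|G\|_{C^1}X^{-c_0})$. When $N\fe>Z$ we note that $(N\fe)^2$ divides $N_{L_i/\QQ}(x)\neq0$, and that each value of this norm occurs $\lap1$ times. These ideals give a relative error $\lap\|G\|_{C^1}/Z$, and so does the tail of the corresponding sum of densities. Now take $Z=X^{c_0/3}$.
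\end{proof}

Our approximation to $a_1$ is the analogue of the function $\hat\alpha$ in \cite[\S~4]{BHB}, namely
\begin{equation}\label{eq:sharp}
a^\sharp(w)=\Omega_1(w/\la_1)\nu_1(w)\sum_{N\fq\le X^{3\kappa\sigma}}\ \prod_{\fp\mid\fq}\Delta_{1,\fp}(w)\qquad(w\in\fo^2),
\end{equation}
where $\fq$ is square-free and coprime to $M$. Put
\[
a_0=(a_1-a^\sharp)1_{\cV},\qquad f(z)=\sum_{\varpi\in\cP}a_0(\varpi^{-1}z),
\]
and define a bounded operator $T$ on $\ell^2(\cV)$ by
\[
(Tg)(y)=\sum_{\alpha\in\Pi_1}\sum_{\beta\in\Pi_2}\ \sum_{z:\ \alpha z=\beta y\in\cV}g(z).
\]
Since $\alpha\varpi w\in\cV$ implies $w\in\cV$, we have
\begin{equation}\label{eq:split}
\mathcal N=\mathcal M+\mathcal E,\qquad\mathcal E=\langle Tf,a_2\rangle,
\end{equation}
where $\mathcal M$ is obtained from $\mathcal N$ on replacing $a_1$ by $a^\sharp$.

Identify $\fo^2$ with $\ZZ^{2\kappa}$ and write $\widehat g(\xi)=\sum_zg(z)e(\xi\cdot z)$. Let $\fM(\sigma)$ be the set of $\xi\in\RR^{2\kappa}$ within distance $X^{\sigma-1/\kappa}$ of a rational point with denominator at most $X^\sigma$. The next lemma contains all that we need to know about $a_0$.

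\begin{lemma}\label{l:f}
The functions $a_0$ and $f$ are $\lap1$. They are supported on elements of $\cV$ with $|w|\ll XY^{-1/2}$ and $|z|\ll X$ respectively. Moreover $\|f\|_2,\|a_2\|_2\ll X\cL^{O(1)}$, and if $\sigma$ is small enough then
\begin{equation}\label{eq:major}
|\widehat f(\xi)|\le X^{2-\sigma}\qquad(\xi\in\fM(\sigma)).
\end{equation}
\end{lemma}

\begin{proof}
In a fixed \'etale $\QQ$-algebra there are $\ll(\cL\tau(l))^{O(1)}$ integers of size $X^{O(1)}$ and absolute norm $l\ge1$. This and \eqref{eq:Delta} bound $a_i(z)$, and also $a^\sharp(z)$ when $i=1$, by $(\cL\tau(l))^{O(1)}$, where $l=|N_{k/\QQ}Q_i(z)|\neq0$. The same bound holds for $f$, since $O(1)$ elements of $\cP$ divide $z$. The same fact counts the $z$ with a given $l$, and the $\ell^2$ bounds follow.

Let $\xi=r/q+\theta\in\fM(3\sigma)$. Lemma \ref{l:equi} evaluates $\widehat{a_1}(\xi)$, and splitting into residue classes evaluates $\widehat{a^\sharp}(\xi)$. In the latter an ideal $\fq$ contributes to the main term only if $\fq\mid q$, because each $\Delta_{1,\fp}$ has mean zero. All such $\fq$ occur in \eqref{eq:sharp}. Hence the two main terms agree, and
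\[\widehat{a_1}(\xi)-\widehat{a^\sharp}(\xi)\ll X^{2-c+O(\sigma)},\]
after decreasing $c$ if necessary. Now write $1_\cV(w)=\sum_{\fe\mid w}\mu(\fe)$, with $\fe$ composed of the primes of the letters. The ideals with $N\fe>X^{2\sigma}$ contribute $\lap X^{2-2\sigma}$ to $\widehat f(\xi)$. For the others we detect $\fe\mid w$ by additive characters. If $\xi\in\fM(\sigma)$, the resulting translates of $\varpi^{\mathsf T}\xi$ lie in $\fM(3\sigma)$. These ideals therefore contribute $\ll X^{2-c+O(\sigma)}$, and \eqref{eq:major} follows.
\end{proof}

\section{Averages over matrices}\label{s:cor}

By a \emph{lattice} we mean an $\fo$-submodule $\La\subseteq\fo^2$ of finite index. It is free if its index ideal is principal. Let $\min\La\ge1$ be the least value of $|z|$ on $\La\setminus\{0\}$. For non-zero $z\in\fo^2$, let $c(z)$ be the norm of the ideal generated by its coordinates.

\begin{lemma}\label{l:lat}
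Let $l,l',R,Z$ lie between $1$ and $X^{O(1)}$, and let $\La$ be a lattice of index $l$.
\begin{enumerate}
\item[(i)] There are $\ll Z^2/l+Z/\min\La$ non-zero $z\in\La$ with $|z|\le Z$, and $\min\La\ll l^{1/2}$. If $\La$ is free then $\La=A\fo^2$ with $|A|\ll l/\min\La$.
\item[(ii)] There are $\lap R^2l$ matrices $\gamma$ with $|\gamma|\le R$ such that $\gamma\La$ is a lattice of index $l'$. In particular there are $\lap R^2$ matrices $A\in M_2(\fo)$ with $|A|\le R$ and $\delta(A)=l'$.
\item[(iii)] A non-zero vector $z$ lies in $\lap c(z)$ lattices of index $l$, and $\sum_{0<|z|\le Z}c(z)^2\lap Z^2$. In particular $\lap Z^2$ lattices of index $l$ have minimum at most $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_1$ be a shortest vector of $\La$, and let $v_2$ be a shortest vector outside $kv_1$. The successive minima of $\La$ over $\ZZ$ form two groups of $\kappa$, of orders $|v_1|^{1/\kappa}$ and $|v_2|^{1/\kappa}$. Minkowski's theorem gives $|v_1||v_2|\asymp l$ and the first two assertions of (i). The module $(v_1,v_2)^{-1}\La$ contains $\fo^2$ with bounded index, and so belongs to a fixed finite list. This gives the third.

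In (ii), the matrix $(b_{rs})=(\gamma v_1,\gamma v_2)$ is integral, with $|b_{rs}|\le R|v_s|$. Its determinant has a prescribed norm, and so takes $\lap1$ values. One of $b_{11}b_{22}$ and $b_{12}b_{21}$ is non-zero. We choose the factors of the other in $O(R^2l)$ ways, and apply the divisor bound.

The first assertion of (iii) follows from the Hermite normal form, used locally in a basis whose first vector is proportional to $z$. For the second, an ideal $\fe$ divides $O((Z/N\fe)^2)$ of the vectors in the sum.
\end{proof}

For $\gamma\in\GL_2(k)$ put
\[
\La_\gamma=\fo^2\cap\gamma^{-1}\fo^2,\qquad C_h(\gamma)=\sum_{z\in\La_\gamma}h(z)\overline{h(\gamma z)}.
\]
The \emph{type} of $\gamma$ is the pair $(l,l')$ of indices of $\La_\gamma$ and $\gamma\La_\gamma$. We say that $\gamma$ is a \emph{unit} at $\fp$ if it lies in $\GL_2(\fo_\fp)$, as it does whenever $\fp\nmid ll'$. Let $\Gamma(H,R)$ be the set of $\gamma$ with $l,l'\le H$ and $|\gamma^{\pm1}|\le R$, which are units away from the primes $\fp_\varpi$, $\varpi\in\cP$. For these $\gamma$ the lattice $\La_\gamma$ is free.

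\begin{lemma}\label{l:dense}
Let $R\ge1$ and $X^{1-\zeta/2}\le X_1\le X$. Suppose that $h$ is supported on $0<|w|\le RX_1$, that $|h|\le R$, and that $|\widehat h|\le RX^{2-\sigma}$ on $\fM(\sigma/2)$. If $\zeta$ is small enough in terms of $\sigma$, then
\[
\sum_{\gamma\in\Gamma(2Y,R)}|C_h(\gamma)|\ll R^{O(1)}X^{-\eta}Y^3X_1^2.
\]
\end{lemma}

\begin{proof}
We may assume that $R$ is less than any convenient small power of $X$, since the bound is otherwise trivial. Put
\[\Sigma(H,R)=H^{-3}X_1^{-2}\sum_{\gamma\in\Gamma(H,R)}|C_h(\gamma)|.\]
We first show that, for $H\le X^2$,
\begin{equation}\label{eq:double}
\Sigma(H,R)^2\lap R^{O(1)}\big(\Sigma(H^2,R^2)+Y^{-1}\big).
\end{equation}
By Cauchy's inequality,
\[
H^6X_1^4\,\Sigma(H,R)^2\le\|h\|_2^2\sum_{\gamma_1,\gamma_2\in\Gamma(H,R)}\Big|\sum_{z\in\fo^2}h(\gamma_1z)\overline{h(\gamma_2z)}\Big|.
\]
Let $\gamma_i$ have type $(l_i,l_i')$. There are $O(H^4/Y)$ pairs of types for which $l_1l_1'$ and $l_2l_2'$ have a common factor. By Lemma \ref{l:lat}, a non-zero $z$ lies in $\La_\gamma$ for $\lap c(z)R^2H$ matrices of a given type. So these pairs contribute $\lap R^{O(1)}H^6X_1^2/Y$ to the sum.

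For the remaining pairs, one of $\gamma_1,\gamma_2$ is a unit at each prime. Hence $\gamma=\gamma_2\gamma_1^{-1}$ lies in $\Gamma(H^2,R^2)$, and $z$ is integral as soon as $\gamma_1z$ and $\gamma_2z$ are. The inner sum is therefore $C_h(\gamma)$. Given $\gamma$, there are $\lap1$ choices for $l_1l_1'$. The module $\gamma_1\fo^2$ is then determined, as it agrees with $\gamma^{-1}\fo^2$ at primes dividing $l_1l_1'$ and with $\fo^2$ elsewhere. Thus $\gamma_1$ is determined up to an element of $\GL_2(\fo)$ of size at most $R^2$. This proves \eqref{eq:double}.

After $\log_2(16/\zeta)$ applications of \eqref{eq:double}, it remains to show that $\Sigma(H,R)\ll R^{O(1)}X^{-\eta}$ for $H=X^{2-2\zeta}$. Let $R_1$ be a small power of $X$, with $RR_1\le X^\zeta$. By Lemma \ref{l:lat}, the matrices of type $(l,l')$ with $\min\La_\gamma\le H^{1/2}/R_1$ contribute
\[
\lap R^{O(1)}\sum_{\min\La\le H^{1/2}/R_1}l\Big(\frac{X_1^2}{l}+\frac{X_1}{\min\La}\Big)\lap\frac{R^{O(1)}HX_1^2}{R_1}
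\]
to $\sum|C_h(\gamma)|$. For the others write $\La_\gamma=A\fo^2$ and $B=\gamma A$. We have $l\gg H/R_1^2$. By Lemma \ref{l:lat}(i) and \eqref{eq:inv} we may suppose that $|A|,|B|\le V$, and that $h(Aw)=0$ unless $0<|w|\le Z$, where
\[V\asymp RR_1H^{1/2},\qquad Z\asymp RR_1^{4\kappa}X_1H^{-1/2}=X^{O(\zeta)}.\]
Take a Schwartz function $\phi\ge0$ on $M_2(k_\infty)$, at least $1$ on the unit ball, whose Fourier transform has compact support. Applying Cauchy's inequality over all pairs $A,B$, we bound the contribution of these $\gamma$ by
\[
\ll V^4\Big(\sum_{0<|w|,|w'|\le Z}|D(w,w')|^2\Big)^{1/2},\qquad
D(w,w')=\sum_{A\in M_2(\fo)}\phi(V^{-1/\kappa}A)h(Aw)\overline{h(Aw')}.
\]

There are $\lap Z^2$ linearly dependent pairs $w,w'$, and for these $D\ll R^2V^4$. For an independent pair, $A\mapsto(Aw,Aw')$ is given by a non-singular integer matrix $\Psi$ of order $4\kappa$, with entries $\ll X^{O(\zeta)}$. Insert the Fourier inversion formula for both factors $h$, with variables $\xi,\xi'$. By Poisson summation, the sum over $A$ is $O(V^4)$ and vanishes unless $\Psi^{\mathsf T}(\xi,-\xi')$ is within $O(V^{-1/\kappa})$ of $\ZZ^{4\kappa}$. This set has measure $O(V^{-4})$ in the torus. On it $\xi$ and $\xi'$ lie in $\fM(O(\zeta))\subseteq\fM(\sigma/2)$. Hence $D\ll R^2X^{4-2\sigma}$. Altogether
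\[
\Sigma(H,R)\lap\frac{R^{O(1)}}{R_1}+(RR_1)^{O(1)}\Big(\frac{H^{1/2}}{X_1}+\frac{X^{4-2\sigma}}{H^2}\Big).
\]
The last two fractions are at most $X^{-\zeta/2}$, and a suitable choice of $R_1$ completes the proof.
\end{proof}

In Lemma \ref{l:dense} the determinants range over a dense set. We now use the variable $\varpi$ to obtain an estimate for a single determinant.

\begin{lemma}\label{l:fixed}
Let $R\ge1$, and let $d$ be an integer with $X^{\zeta/4}\le d\le X^\zeta$, all of whose prime factors are less than $Y$. Let $\mathcal A$ be the set of $A\in M_2(\fo)$ with $\delta(A)=d$ and $|A|\le Rd^{1/2}$. Then, for any complex numbers $c_A$ of modulus at most $1$,
\[
\Big\|\sum_{A\in\mathcal A}c_A\,f\circ A\Big\|_2\ll R^{O(1)}X^{1-\eta}d^{1/2}.
\]
\end{lemma}

\begin{proof}
Again we may suppose that $R$ is less than a small power of $X$. Put $h=d^{-1}\sum_Ac_Af\circ A$, a function on $\fo^2$, and $X_1=Xd^{-1/2}$. We have $\#\mathcal A\lap R^2d$. The Fourier transform of $f\circ A$ at $\xi$ is the mean of $\widehat f(\xi')$ over the $d$ solutions of $A^{\mathsf T}\xi'\equiv\xi$ (mod $\ZZ^{2\kappa}$). These lie in $\fM(\sigma)$ when $\xi\in\fM(\sigma/2)$. By Lemma \ref{l:f} and \eqref{eq:inv}, we may thus apply Lemma \ref{l:dense} to $h$, with $X^{o(1)}R^{O(1)}$ in place of $R$.

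The definition of $f$ gives
\[
d\,\|h\|_2^2=\sum_{A\in\mathcal A}\sum_{\varpi\in\cP}c_A\sum_{u\in\La(A,\varpi)}a_0(u)\overline{h(A^{-1}\varpi u)},
\]
where $\La(A,\varpi)=\fo^2\cap\varpi^{-1}A\fo^2$. This lattice agrees with $\varpi^{-1}A\fo^2$ at primes dividing $d$, and with $\fo^2$ elsewhere. So it has index $d$. Together with $\varpi$ it determines $A\fo^2$, which leaves $\ll R^{O(1)}$ choices for $A$. Lemma \ref{l:lat}(iii) shows that $\sum_\La\sum_{u\in\La}|a_0(u)|^2\lap X^2/Y$, where $\La$ runs over the lattices of index $d$. Cauchy's inequality over the pairs $(\La,u)$ now yields
\begin{equation}\label{eq:katai}
d^2\|h\|_2^4\lap\frac{dX_1^2}{Y}\sum_{\La(A,\varpi)=\La(A',\varpi')}\Big|\sum_{u\in\La(A,\varpi)}h(A^{-1}\varpi u)\overline{h(A'^{-1}\varpi'u)}\Big|.
\end{equation}
The vector $A^{-1}\varpi u$ runs over a lattice of index $\delta(\varpi)$, so that each inner sum is $\lap R^{O(1)}X_1^2/Y$. The terms with $\varpi=\varpi'$ therefore contribute $\lap R^{O(1)}dX_1^2$ to the sum.

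When $\varpi\neq\varpi'$ put $\gamma=A'^{-1}\varpi'\varpi^{-1}A$. The equality of the lattices makes $\gamma$ a unit at the primes dividing $d$. Checking one prime at a time, we see that $\gamma$ has type $(\delta(\varpi),\delta(\varpi'))$ and that $\La_\gamma=A^{-1}\varpi\La(A,\varpi)$. Hence the inner sum is $C_h(\gamma)$, with $\gamma\in\Gamma(2Y,O(R^{O(1)}))$. Let $r(\gamma)$ be the number of quadruples which produce $\gamma$. We claim that
\begin{equation}\label{eq:energy}
\sum_\gamma r(\gamma)^2\lap R^{O(1)}d^2.
\end{equation}
The type of $\gamma$ determines $\varpi$ and $\varpi'$. Suppose that $A_1$ and $A_2$ occur as $A$ in two representations of $\gamma$. For $i=1,2$, the module $\gamma^{-1}\fo^2$ agrees with $A_i^{-1}\varpi\fo^2$ at $\fp_\varpi$, and with $A_i^{-1}\varpi'^{-1}\fo^2$ at $\fp_{\varpi'}$. So $B=A_2\bar A_1$ preserves the image of $\varpi$ modulo $\fp_\varpi$, and the image of $\bar\varpi'$ modulo $\fp_{\varpi'}$. These images are $J_1$-stable lines, whence
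\[\fp_\varpi\fp_{\varpi'}\mid\det[B,J_1].\]
If $B\notin k_1$ then \eqref{eq:comm} leaves $O(1)$ choices of $\varpi,\varpi'$ for each of the $\lap R^4d^2$ pairs $A_1,A_2$. If $B\in k_1$ then $B$ is an integer of $k_1$ with absolute norm $d^2$, and so takes $\lap1$ values. In that case there are $\lap R^2dY^2\le R^2d^2$ choices for $A_1,A_2,\varpi,\varpi'$. Finally $A_1,\varpi,\varpi'$ leave $\ll R^{O(1)}$ choices for $\gamma$. This proves \eqref{eq:energy}.

By Cauchy's inequality, \eqref{eq:energy} and Lemma \ref{l:dense}, we have
\[
\sum_\gamma r(\gamma)|C_h(\gamma)|\lap R^{O(1)}d\Big(\frac{X_1^2}{Y}\sum_\gamma|C_h(\gamma)|\Big)^{1/2}\ll R^{O(1)}X^{-\eta}dYX_1^2.
\]
Thus \eqref{eq:katai} gives $\|h\|_2\ll R^{O(1)}X^{-\eta}X_1$, as required.
\end{proof}

\section{The bilinear form}\label{s:bil}

In this section we bound $\mathcal E$. The following lemma is where we use the fact that $k_1\neq k_2$.

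\begin{lemma}\label{l:lines}
Let $\{i,i'\}=\{1,2\}$ and $1\le r\le j$. Take distinct letters $\pi_1,\dots,\pi_r\in\cO_i$. Modulo each $\fp_{\pi_l}$, fix a non-zero vector $y_l$ and a $J_i$-stable line. Once the last $j-r$ letters of $\alpha\in\Pi_{i'}$ are given, there is at most one choice of the others for which every $\alpha y_l$ lies on the corresponding line.
\end{lemma}

\begin{proof}
Absorb the given letters into the $y_l$. The condition at $\fp_{\pi_l}$ defines a proper subspace of the plane $\cO_{i'}/\fp_{\pi_l}\cO_{i'}$, since otherwise $y_l$ would be an eigenvector of both $J_1$ and $J_2$. So if $\rho,\rho'$ are two suitable products of $r$ letters, then $\rho\bar\rho'=u+vJ_{i'}$ with $\fp_{\pi_1}\cdots\fp_{\pi_r}\mid v$. However $\rho\bar\rho'=\det(\rho')(1+o(1))$ by \eqref{eq:close}, so that $N_{k/\QQ}(v)=o(U^r)$. Hence $v=0$ and $\delta(\rho)\delta(\rho')$ is a square. Both factors are square-free, and so $\rho$ and $\rho'$ have the same letters.
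\end{proof}

\begin{lemma}\label{l:E}
If $\ve$ is small enough in terms of $\sigma$ and $\zeta$, then
\[\mathcal E\ll X^2\cL^{O(1)}U^{j(1-\ve^4/2)}.\]
\end{lemma}

\begin{proof}
Choose an even integer $s$ so that $N=U^{js}$ satisfies $N=X^{\zeta/2+o(1)}$, and write $n=js$. Then $n\asymp\cL/\log\cL$. In particular $2n\le U^{1-\ve}$ and $n=U^{1-\ve+o(1)}$, and $C^n\lap1$ for any constant $C$. We shall prove that
\begin{equation}\label{eq:power}
\langle(T^*T)^{s/2}f,f\rangle\lap X^2N^{1-\ve^4}.
\end{equation}
The spectral theorem and Jensen's inequality give $\|Tf\|_2^s\le\|f\|_2^{s-2}\langle(T^*T)^{s/2}f,f\rangle$. Thus \eqref{eq:power} implies that $\|Tf\|_2\le\max(X,\|f\|_2)\,U^{j(1-\ve^4+o(1))}$. The lemma then follows from \eqref{eq:split} and Lemma \ref{l:f}.

A \emph{word} is a sequence $(\alpha_1,\beta_1,\dots,\alpha_s,\beta_s)$, where $(\alpha_t,\beta_t)$ lies in $\Pi_1\times\Pi_2$ for odd $t$ and in $\Pi_2\times\Pi_1$ for even $t$. It consists of $2n$ letters, and there are at most $N^2$ words. Given $z_0$, put $z_t=\beta_t^{-1}\alpha_tz_{t-1}$, and write $z_s=\gamma z_0$. By \eqref{eq:close} we have $|\gamma^{\pm1}|\lap1$. Call $z_0$ \emph{admissible} if all the $z_t$ and all the $\alpha_tz_{t-1}$ lie in $\cV$. The left side of \eqref{eq:power} is
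\[
\sum_{\text{words}}\ \sum_{z_0\text{ admissible}}f(z_0)\overline{f(\gamma z_0)}.
\]

\emph{Step 1: repeated letters.}
An occurrence of a letter is \emph{old} if the same letter appears earlier in the word. Consider first the words in which the $\beta_t$ contain at least $\ve^3n$ old letters in all. Fix $z_0$ and the positions of these letters, and build the word from left to right, choosing $\beta_t$ before $\alpha_t$. (These two have no letter in common.) There are at most $U$ choices for any letter of $\beta_t$, and at most $2n\le U^{1-\ve}$ for an old one. Since $z_{t-1}\in\cV$ and $\alpha_tz_{t-1}\in\beta_t\fo^2$, Lemma \ref{l:lines} with $r=j$ then determines $\alpha_t$. These words contribute $\lap X^2N^{1-\ve^4}$, and we discard them.

If a letter $\pi$ first occurs in some $\beta_t$, then it confines $z_0$ to a line modulo $\fp_\pi$. So for each remaining word, the admissible $z_0$ lie in a lattice of index at least $N^{1-\ve^3}$. By Lemma \ref{l:lat}(i) the word contributes $\lap X^2N^{-1+\ve^3}$. We may therefore discard any further set of $\lap N^{2-\ve^2}$ words. In particular we discard those with at least $\ve n$ old letters, of which there are at most $4^nN^2U^{-\ve^2n}$. In the words that are left, the letters which occur more than once fill at most $2\ve n$ positions.

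\emph{Step 2: recovering a word from $\gamma$.}
Put $\alpha_{s+1}=1$, and define integral matrices by
\[g_1=\alpha_1,\qquad g_{t+1}=\alpha_{t+1}\bar\beta_tg_t\qquad(1\le t\le s).\]
Then $g_{s+1}=\det(\beta_1\cdots\beta_s)\gamma$. For an integral matrix $g$, let $\cF_i(g)$ be the set of letters $\pi\in\cO_i$ such that $\fp_\pi$ divides $\det g$ exactly once and the image of $g$ modulo $\fp_\pi$ is a $J_i$-stable line. Put $\ell_t=\#\cF_i(g_t)$, where $i=i(t)$ is the index with $\beta_t\in\Pi_i$.

Choose a word uniformly at random among all words, and condition on the letters preceding $\alpha_t$. Only those letters can lie in $\cF_i(g_t)$. For $r\le j$ given letters to do so, $\alpha_t$ must send a given line to one of at most two $J_i$-stable lines, modulo each of $r$ primes. By Lemma \ref{l:lines}, the conditional expectation of $\binom{\ell_t}{r}$ is therefore at most $(4n(\log U)^2/U)^r\le1$. It follows that the conditional expectation of $(2j+\ell_t)^j$ is bounded, and hence that $\prod_t(2j+\ell_t)^j$ has expectation $\lap1$. After discarding $\lap N^{2-\ve}$ words we may assume that
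\begin{equation}\label{eq:good}
\prod_{t\le s}(2j+\ell_t)^j\le N^\ve.
\end{equation}
We call the surviving words \emph{good}.

We sort the good words into classes, according to the multiset of letters in the $\alpha_t$ and the multiset of letters in the $\beta_t$. There are at most $U$ letters, so that the number of classes is at most
\begin{equation}\label{eq:classes}
\binom{\lfloor U\rfloor+n}{n}^2\lap(U/n)^{2n}\lap N^{2\ve}.
\end{equation}
We claim that, within a class, each $\gamma$ comes from at most $N^{6\ve}$ good words. There are at most $(2n)^{2\ve n}\le N^{2\ve}$ ways to place the repeated letters. By \eqref{eq:good} there are at most $N^{2\ve}(\sum_{u\ge2}u^{-2})^s\le N^{2\ve}$ sequences $(\ell_t)$. Fix these data. The class and $\gamma$ determine $g_{s+1}$, and we work backwards from there.

Suppose that $g_{t+1}$ is known, and let $i=i(t)$. As $\alpha_{t+1}\bar\beta_t$ lies in $\cO_i$, each of its unrepeated letters belongs to $\cF_i(g_{t+1})$. For the same reason, any element of $\cF_i(g_{t+1})$ which is not one of its letters belongs to $\cF_i(g_t)$. Thus the unknown letters of $\alpha_{t+1}$ and $\beta_t$ lie in a known set with at most $2j+\ell_t$ elements. Choosing them determines $g_t$. The total number of choices is at most $\prod_t(2j+\ell_t)^{2j}\le N^{2\ve}$, which proves the claim.

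\emph{Step 3: summing over $\gamma$.}
Fix a class. Let $q$ be the product of $\delta(\pi)^2$ over all occurrences of repeated letters, so that $q\le N^{O(\ve)}$. For vectors with $z_0,\gamma z_0\in\cV$, admissibility depends only on $z_0$ modulo $q$. To see this, consider one prime $\fp$. If $\fp$ belongs to at most one position in the word, then each intermediate vector is obtained from $z_0$ or from $\gamma z_0$ by a unit at $\fp$, and there is no condition. If it belongs to $\mu\ge2$ positions, then the conditions depend only on $z_0$ modulo $\fp^{\mu+1}$.

Let $\gamma$ have type $(d,d')$. Then $d$ divides $\delta(\beta_1\cdots\beta_s)$, and it is divisible by $\delta(\pi)$ for each unrepeated letter $\pi$ of a $\beta_t$. Hence $N^{1-2\ve}\le d\lap N$. The ratio $d'/d=\delta(\gamma)=X^{o(1)}$ is determined by the class. So there are $\lap1$ types, and we fix one. The lattice $\La_\gamma$ is free, since the primes $\fp_\pi$ are principal.

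Let $R\ge1$. By Lemma \ref{l:lat} there are $\lap d^2/R^2$ matrices $\gamma$ with $\min\La_\gamma\le d^{1/2}/R$, and a word producing one of them contributes $\lap X^2/d$. For every other $\gamma$ we write $\La_\gamma=A\fo^2$ and $B=\gamma A$, where
\[\delta(A)=d,\qquad\delta(B)=d',\qquad|A|,|B|\lap Rd^{1/2}.\]
By Step 2, the corresponding good words contribute at most
\[
N^{6\ve}\sum_{w_0\bmod q}\ \sum_B\sum_A\Big|\sum_{w\equiv w_0\ (\mathrm{mod}\ q)}f(Aw)\overline{f(Bw)}\Big|.
\]
There are $\lap R^2d$ choices for $B$, and $\|f\circ B\|_2\lap Xd^{-1/2}$. On replacing the absolute values by coefficients $c_A$, we see from Cauchy's inequality and Lemma \ref{l:fixed} that the sum over $A$ is $\lap R^{O(1)}X^{2-\eta}$. In view of \eqref{eq:classes}, the good words contribute
\[
\lap X^2N^{1+O(\ve)}\big(R^{-2}+R^{O(1)}X^{-\eta}\big)
\]
in total. We take $R$ to be a small power of $X$, independent of $\ve$ and $j$, so that the bracket saves a power of $X$. This gives \eqref{eq:power} once $\ve$ is small enough.
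\end{proof}

\section{Estimation of the main term}\label{s:main}

\begin{lemma}\label{l:M}
If $\sigma$ is small enough, then $\mathcal M\gg X^2U^j\cL^{-3}$.
\end{lemma}

\begin{proof}
Fix $\alpha,\varpi,\beta$ and put $\gamma=(\alpha\varpi)^{-1}\beta$. The contribution of this triple is
\[\sum_ya_2(y)1_\cV(\beta y)a^\sharp(\gamma y).\]
The support of $a_2$ lies in $\cV$, so that the condition $\beta y\in\cV$ need only be imposed at primes dividing $\det\beta$. For $\fp\nmid M$ let $\mathcal R_\fp$ be the set of $y\in\fo_\fp^2$ with $\gamma y\in\fo_\fp^2$, subject also to $\beta y\not\equiv0$ (mod $\fp$) if $\fp\mid\det\beta$. Put
\[
I_\fp=\int_{\mathcal R_\fp}(1+\Delta_{2,\fp}(y))\,dy,\qquad
I'_\fp=\int_{\mathcal R_\fp}\Delta_{1,\fp}(\gamma y)(1+\Delta_{2,\fp}(y))\,dy.
\]
We insert \eqref{eq:sharp} and apply Lemma \ref{l:equi} for each $\fq$, with $G(y)=\Omega_1(\la_2\gamma y/\la_1)$ and a modulus $q\le X^{O(\sigma)}$. Recall that $\la_2\gamma/\la_1=1+o(1)$, and that $\gamma$ leaves $\nu_1$ invariant. The contribution is therefore
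\begin{equation}\label{eq:main}
X^2\Big(\int\Omega_1\Omega_2+o(1)\Big)\Big(\int\nu_1\nu_2\Big)\mathfrak S+O(X^{2-c+O(\sigma)}),
\end{equation}
where
\[
\mathfrak S=\prod_{\fp\nmid M}I_\fp\sum_{N\fq\le X^{3\kappa\sigma}}\ \prod_{\fp\mid\fq}\frac{I'_\fp}{I_\fp}.
\]

We estimate the local factors by \eqref{eq:Delta}, writing $p=N\fp$. Suppose first that $\fp\nmid\det(\alpha\varpi\beta)$. Then $I_\fp=1$ and $I'_\fp=\int\Delta_{1,\fp}(\gamma y)\Delta_{2,\fp}(y)\,dy$. Up to units, $Q_1(\gamma y)$ and $Q_2(y)$ are $Q_1(\beta y)$ and $Q_2(\beta y)$. They vanish together modulo $\fp$ only when $y\equiv0$. Hence $I'_\fp\ll p^{-2}$.

Suppose next that $\fp\mid\det\beta$. Then $I_\fp=1+O(p^{-1})$. On $\mathcal R_\fp$ the vector $\beta y$ is an eigenvector of $J_2$ modulo $\fp$, so that $\fp\nmid Q_1(\gamma y)$. Hence $I'_\fp\ll p^{-1}$.

Finally let $\fp\mid\det(\alpha\varpi)$. We substitute $y=\gamma^{-1}w$, with $w\in\fo_\fp^2$ and $dy=p^{-1}dw$. Outside a set of $w$ of measure $p^{-1}$, the vector $\beta y=\alpha\varpi w$ is an eigenvector of $J_1$ modulo $\fp$, so that $\fp\nmid Q_2(y)$. Thus $I_\fp=p^{-1}(1+O(p^{-1}))$. Moreover $I'_\fp\ll p^{-1}\int|\Delta_{1,\fp}|\ll p^{-2}$.

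The last two cases concern $2j+1$ primes, each of norm at least $U$. The constants in these estimates are independent of $S$. Since $S$ contains all primes up to a large bound, we have $\prod_{\fp\nmid M}(1+|I'_\fp|/I_\fp)\le\frac32$ for large $X$. Hence
\[\mathfrak S\ge\tfrac12\prod_{\fp\nmid M}I_\fp\gg U^{-j}Y^{-1}.\]
By \eqref{eq:pos}, the expression \eqref{eq:main} is $\gg X^2U^{-j}Y^{-1}$ when $\sigma$ is small. There are at least $U^{2j}(\log U)^{-4j}Y\cL^{-2}$ triples $\alpha,\varpi,\beta$, and the lemma follows.
\end{proof}

It remains to choose the parameters. We fix $\sigma$ as Lemmas \ref{l:f} and \ref{l:M} require, then $\zeta$ as in Lemma \ref{l:dense}, and then $\ve$ as in Lemma \ref{l:E}. Since $U\ge\cL$, we obtain
\[
\mathcal E/\mathcal M\ll\cL^{O(1)-j\ve^4/2},
\]
where the exponent $O(1)$ does not depend on $j$. For large $j$ this tends to zero, so that $\mathcal N>0$ for all large $X$. Theorem \ref{t:SA} now follows from Lemma \ref{l:suffice}.

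\end{document}
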